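\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{leftmargin=6ex}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pol}{\mathbb{P}}
\newcommand{\grid}{\mathcal{M}}
\newcommand{\grids}{\mathbb{M}}
\newcommand{\hor}{\widehat{\mathcal{M}}}
\newcommand{\bis}{\mathcal{B}}
\newcommand{\stars}{\mathcal{S}}
\newcommand{\allstars}{\mathbb{S}}
\newcommand{\est}{\mathcal{E}}
\newcommand{\Pro}{\mathcal{P}_{\grid}}
\newcommand{\en}[1]{\|#1\|_a}
\newcommand{\dual}[2]{\langle #1,\,#2\rangle}
\newcommand{\one}{\mathbf{1}}
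\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Refine}{Refine}
\DeclareMathOperator{\Solve}{Solve}

\begin{document}

\title{Instance optimality without oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Optimality results for adaptive finite element methods involve, besides the error, an oscillation of the data. We devise a method that is instance optimal for the energy norm error alone, for every load in $H^{-1}$, for bounded measurable coefficients, and in any dimension and polynomial degree. With high probability, its error on $O(N)$ elements is at most $1+\delta$ times the best error attainable with $c\delta N$ bisections. The method needs neither coarsening nor a~priori information, and it accesses the data through only $O(N)$ evaluations with finite element functions. Its two ingredients are random marking and random test functions. We prove that their classical counterparts fail: D\"orfler and maximum marking are not even rate optimal when driven by the estimator with error-dominated oscillation, and every deterministic algorithm needs exponentially many evaluations.
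\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

An adaptive finite element method is meant to approximate the solution of a boundary value problem about as well as the best mesh of comparable size. The existing theory confirms this expectation only for a modified question. Either the error is augmented by an \emph{oscillation}, which measures how well the data can be approximated, or a routine that approximates the data at a suitable rate is taken for granted. The classical oscillations may decay more slowly than the error. Moreover, they cannot be determined from the finitely many numbers that a finite element code extracts from the data.

In this article we show that the expectation can be met for the error itself, for every load, and with finite information.

We consider the Dirichlet problem
\begin{equation}
\label{eq:pde}
 -\divo(A\nabla u)=f \quad\text{in }\Omega\subset\R^d,
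 \qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
with a bounded, symmetric and uniformly elliptic coefficient $A$, a load $f\in H^{-1}(\Omega)$, and energy norm $\en{\cdot}$. Let $U_\grid$ be the Galerkin approximation of fixed degree over a conforming mesh $\grid$ that arises from an initial mesh by $|\grid|$ bisections. The benchmarks for adaptivity are
\begin{equation}
\label{eq:sigma}
 \sigma_n(u):=\min_{|\grid|\le n}\en{u-U_\grid}
 \qquad\text{and}\qquad
 |u|_s:=\sup_{n\in\N_0}\,(n+1)^s\sigma_n(u),\quad s>0 .
\end{equation}
A method is \emph{instance optimal} if its meshes satisfy $\en{u-U_\grid}\le C\sigma_n(u)$ for all $n\le c|\grid|$. It is \emph{rate optimal} if it has the weaker property $|\grid|^s\en{u-U_\grid}\le C_s|u|_s$.

Let us recall what is known. Optimal rates go back to Binev, Dahmen, and DeVore~\cite{BDD}, who employ coarsening, and to Stevenson~\cite{Ste07}, who does not; see also Casc\'on et al.~\cite{CKNS} and Carstensen et al.~\cite{CFPP}. Recently, Diening and Storn~\cite{DS} obtained them for the marking of D\"orfler~\cite{Doe} with any bulk parameter below one, and Li~\cite{Li} obtained them for maximum marking. Instance optimality without coarsening was proved for $d=2$ by Diening, Kreuzer, and Stevenson~\cite{DKS}; see Innerberger and Praetorius~\cite{IP} for higher degrees. For the Poisson problem with $f\in L^2(\Omega)$, their result reads
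\begin{equation}
\label{eq:DKS}
 \en{u-U_\grid}^2+\osc(f,\grid)^2
 \le C\min_{|\grid_*|\le c|\grid|}
 \big(\en{u-U_{\grid_*}}^2+\osc(f,\grid_*)^2\big),
\end{equation}
and they point out that the plain error is not covered. Loads in $H^{-1}(\Omega)$ and rough coefficients are treated by Cohen, DeVore, and Nochetto~\cite{CDN}, by Bonito, DeVore, and Nochetto~\cite{BDN}, and in the survey of Bonito et al.~\cite{BCNV}. These works obtain rates with the help of separate routines for data approximation.

An example in \cite{CDN} shows that even data terms measured in $H^{-1}$ may be asymptotically larger than the error. Kreuzer and Veeser~\cite{KV} cure this defect by an estimator whose oscillation is \emph{error-dominated}, and in \cite{KV19} they prove that it drives a convergent method. Their estimator is equivalent to the plain error for all $f\in H^{-1}(\Omega)$, so one may hope to delete the oscillation in \eqref{eq:DKS}. Two obstacles remain. First, no fixed number of bisections reduces the error for a general load, so the contraction behind the classical theory is lost. Second, the residual norm cannot be bounded with finitely many evaluations $\dual{f}{v}$, see \cite[Lemma~2]{KV}, so the estimator is not computable without a~priori knowledge of $f$.

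We overcome each obstacle by a random choice; see \S\ref{s:abstract} and \S\ref{s:real}.
\begin{itemize}
\item \emph{Random marking.} In each step, one vertex is drawn with probability proportional to its squared indicator, and the elements around it are bisected. The analysis does not ask whether this reduces the error. It counts how often the step performs a bisection of an optimal mesh.
\item \emph{Random test functions.} Each vertex patch receives a bounded number of Gaussian finite element functions, and its indicator is the mean square of the residual tested with them. These functions are reused for many steps, although they influence all subsequent meshes.
\end{itemize}
The resulting method has no marking parameter. For $N=1,2,4,\dots$, it produces nested meshes $\grid_N$ and Galerkin approximations $U_N$. Our main result, Theorem~\ref{T:main}, states that $|\grid_N|\le CN$, that $CN$ evaluations of the data suffice to compute $U_N$, and that, for all $\delta\in(0,1]$ and $n\le c\delta N$,
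\begin{equation}
\label{eq:main}
 \en{u-U_N}^2\le(1+\delta)\,\sigma_n(u)^2
 \qquad\text{with probability at least }1-\frac{C}{\delta N}.
\end{equation}
The constants do not depend on $f$, and they depend on $A$ only through its ellipticity bounds. In comparison with \eqref{eq:DKS}, the oscillation has disappeared, the constant in front of the best error is close to one, and dimension, load and coefficient are arbitrary. Random marking gives the same bound when it is driven by the estimator of \cite{KV}; see Theorem~\ref{T:KV}.

In \S\ref{s:limits} we show that the classical tools cannot achieve this, and we quantify the price of our approach.
\begin{itemize}
\item Driven by the estimator of \cite{KV}, neither D\"orfler marking nor maximum marking is rate optimal, for any parameter and any $s>0$.
\item A deterministic algorithm needs $2^{cn}$ evaluations of $f$ in order to compete with $\sigma_n(u)$. For $s<1/2$, its worst error over $\{|u|_s\le1\}$ after $m$ evaluations is at least of order $(\log m)^{-s}$, whereas \eqref{eq:main} gives $m^{-s}$.
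\item We count evaluations, as in \cite{KV}, and not the work spent inside them. Our test functions are local, but they live on very fine meshes. Without a~priori information on $f$, this is unavoidable for any algorithm.
\end{itemize}

Several ideas used below have a history. Drawing proportionally to a squared error is the seeding rule of Arthur and Vassilvitskii~\cite{AV} for clustering, and counting the hits of an optimal configuration follows the analysis of this rule by Aggarwal, Deshpande, and Kannan~\cite{ADK}. For a \emph{known} function, near-best meshes are provided by the tree algorithms of Binev and DeVore~\cite{BD}, Binev~\cite{Bin}, and Binev, Fierro, and Veeser~\cite{BFV}. Gaussian sketches of residuals appear in Smetana, Zahm, and Patera~\cite{SZP}. Brugiapaglia et al.~\cite{BNMP} use randomly selected test functions to recover sparse solutions, and Storn~\cite{Sto} uses random point samples to approximate rough loads. In compressed sensing, Baraniuk et al.~\cite{BCDH} show that tree-sparse vectors are determined by linearly many measurements. Cohen, Dahmen, and DeVore~\cite{CDD} show that instance optimality in $\ell^2$ from few measurements is possible only in probability, and our deterministic lower bound adapts their trace argument.

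\section{Model problem and discretization}
\label{s:model}

This section fixes the problem, the meshes, and the information that an algorithm may use.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. For a union $\omega$ of simplices, $\|\cdot\|_\omega$ is the norm of $L^2(\omega)$. The space $H^1_0(\omega)$ refers to the interior of $\omega$ and carries the norm $\|\nabla\cdot\|_\omega$. Its members are extended by zero, and its dual is $H^{-1}(\omega)$. Let $A\in L^\infty(\Omega;\R^{d\times d})$ be symmetric with eigenvalues in $[\alpha_0,\alpha_1]$, $\alpha_0>0$, and set
\[
 a(v,w):=\int_\Omega A\nabla v\cdot\nabla w,
 \qquad \en{v}:=a(v,v)^{1/2}.
\]
Given $f\in H^{-1}(\Omega)$, the weak solution of \eqref{eq:pde} is the function $u\in H^1_0(\Omega)$ with $a(u,v)=\dual{f}{v}$ for all $v\in H^1_0(\Omega)$.

\medskip
We refine by the bisection of Maubach~\cite{Mau} and Traxler~\cite{Tra}, which for $d=2$ is newest vertex bisection. The conforming initial mesh $\grid_0$ is assumed to satisfy the matching condition of Stevenson~\cite[\S4]{Ste08}; this can always be arranged by an initial refinement. We fix a polynomial degree $p\ge1$. Unless stated otherwise, the constants hidden in $\lesssim$ and $\simeq$ depend only on $\grid_0$, $d$, $p$, $\alpha_0$ and $\alpha_1$.

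The simplices obtainable from $\grid_0$ form a binary forest. We write $\gen K$ for the generation of such a simplex $K$ and $h_K$ for its diameter. Let $\grids$ be the set of conforming refinements of $\grid_0$. For $\grid\in\grids$, let $\bis(\grid)$ be the set of simplices that have been bisected to create $\grid$, and put
\[
 |\grid|:=\#\bis(\grid)=\#\grid-\#\grid_0 .
\]
We write $\grid\le\grid'$ if $\bis(\grid)\subset\bis(\grid')$. For $\mathcal R\subset\grid$, let $\Refine(\grid,\mathcal R)$ be the smallest refinement of $\grid$ in $\grids$ in which all elements of $\mathcal R$ are bisected. We use the following facts from \cite{Ste08}; see also \cite{BDD,CKNS}.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} All simplices are uniformly shape regular and satisfy $h_K^d\simeq2^{-\gen K}$. Hence there are constants $n_0$ and $g_0$ such that, in any $\grid\in\grids$, at most $n_0$ elements share a vertex, and their generations differ by at most $g_0$.
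\item\label{B2} The simplices of any fixed generation form a mesh in $\grids$. For $\grid,\grid'\in\grids$, the overlay $\grid\vee\grid'$ defined by $\bis(\grid\vee\grid')=\bis(\grid)\cup\bis(\grid')$ belongs to $\grids$.
\item\label{B3} For each $K'\in\Refine(\grid,\mathcal R)\setminus\grid$, there is $K\in\mathcal R$ with $\gen K'\le\gen K+1$ and $\dist(K',K)\lesssim2^{-\gen K'/d}$.
\item\label{B4} If $\grid$ arises from $\grid_0$ by successive calls of $\Refine$ with sets $\mathcal R_1,\dots,\mathcal R_k$, then $|\grid|\lesssim\#\mathcal R_1+\dots+\#\mathcal R_k$.
\end{enumerate}

The \emph{star} $S$ of a vertex $z$ of $\grid$ is the set of elements of $\grid$ containing $z$, labelled with $z$. We denote the union of its elements by $\omega_S$ and the piecewise affine hat function of $z$ by $\phi_S$. Let $\stars(\grid)$ be the set of stars of $\grid$, and let $\allstars:=\bigcup_{\grid\in\grids}\stars(\grid)$. Each element of $\grid$ belongs to exactly $d+1$ stars of $\grid$. Given a comparison mesh $\grid_*\in\grids$, we call
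\[
 \G(\grid_*):=\{S\in\allstars\mid S\text{ contains an element of }\bis(\grid_*)\}
\]
the set of \emph{good stars}. Refining a good star performs a bisection that $\grid_*$ performs, too.

\begin{lem}[Counting stars]
\label{L:count}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There is a constant $C_\G$ with $\#\G(\grid_*)\le C_\G|\grid_*|$ for all $\grid_*\in\grids$.
\item The meshes of an increasing sequence in $\grids$ that ends with $\grid$ have altogether at most $2(d+1)\#\grid$ different stars.
\end{enumerate}
\end{lem}

\begin{proof}
A star containing $K$ consists of simplices that touch $K$ and whose generations differ from $\gen K$ by at most $g_0$. Simplices of equal generation do not overlap. By \ref{B1} and a comparison of volumes, there are thus only boundedly many such simplices, and so only boundedly many such stars. This proves (i).

For (ii), consider a star of one of the meshes. If all its elements belong to the preceding mesh, then it is a star of the preceding mesh. Hence every new star contains a new element, and each new element accounts for at most $d+1$ new stars. The meshes have altogether at most $\#\grid+|\grid|\le2\#\grid$ different elements.
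\end{proof}

Let $\V(\grid)$ be the space of functions in $H^1_0(\Omega)$ that are polynomials of degree at most $p$ on each element of $\grid$. The Galerkin approximation $U_\grid\in\V(\grid)$ is defined by $a(U_\grid,V)=\dual{f}{V}$ for all $V\in\V(\grid)$. It satisfies
\begin{equation}
\label{eq:pyth}
 \en{u-V}^2=\en{u-U_\grid}^2+\en{U_\grid-V}^2
 \qquad\text{for all }V\in\V(\grid).
\end{equation}
Its computation requires numbers of the form
\begin{equation}
\label{eq:info}
 \dual{f}{v}\qquad\text{and}\qquad a(w,v),
\end{equation}
where $v$ and $w$ are continuous piecewise polynomials and $v=0$ on $\partial\Omega$. We call any such number an \emph{evaluation} of the data and assume that it is available exactly. The method of our main result learns nothing else about $f$ and $A$.

\section{Adaptivity with random marking}
\label{s:abstract}

We now introduce and analyze the adaptive method for an abstract class of indicators. Throughout, we allow for approximations other than the Galerkin one, which will permit us to save most of the linear solves.

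\subsection{Local residual norms}

The residual of $V\in H^1_0(\Omega)$ is given by
\[
 \dual{\Res(V)}{v}:=\dual{f}{v}-a(V,v)=a(u-V,v).
\]
We measure it on stars, and only up to a prescribed resolution. To this end, we fix a \emph{horizon} $\hor\in\grids\cup\{\infty\}$, with the convention $\grid\le\infty$ for all $\grid\in\grids$. If $\hor=\infty$, we set $\W(S):=H^1_0(\omega_S)$. Otherwise, $\W(S)$ consists of those functions in $H^1_0(\omega_S)$ that are piecewise polynomials of degree at most $p+1$ over $\grid\vee\hor$, where $\grid$ is any mesh with star $S$. This space does not depend on the choice of $\grid$. For $S\in\allstars$ and finite $\stars\subset\allstars$, define
\[
 \eta(V,S):=\sup_{w\in\W(S),\ \|\nabla w\|_{\omega_S}\le1}\dual{\Res(V)}{w},
 \qquad
 \eta(V,\stars)^2:=\sum_{S\in\stars}\eta(V,S)^2 .
\]
The next lemma collects the two a~posteriori bounds that we need. The second one is a variant of the localized upper bound in \cite{Ste07,CKNS}.

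\begin{lem}[Lower and localized upper bound]
\label{L:bounds}
There are constants $C_1,C_2\ge1$ such that, for all $\grid,\grid_*\in\grids$ with $\grid_*\le\hor$ and all $V\in\V(\grid)$,
\begin{align}
\label{eq:lower}
 \eta(V,\stars(\grid))^2&\le C_1\en{u-V}^2,
\\
\label{eq:upper}
 \en{U_{\grid\vee\grid_*}-V}^2
 &\le C_2\Big(\eta\big(V,\stars(\grid)\cap\G(\grid_*)\big)^2+\en{U_\grid-V}^2\Big).
\end{align}
\end{lem}

\begin{proof}
We have $\eta(V,S)\le\alpha_1\|\nabla(u-V)\|_{\omega_S}$, and each element belongs to $d+1$ stars. This gives \eqref{eq:lower}.

For \eqref{eq:upper}, set $v:=U_{\grid\vee\grid_*}-V$, and let $I:H^1_0(\Omega)\to\V(\grid)$ be the interpolation of Scott and Zhang~\cite{SZ}. It obtains the value at a Lagrange node by averaging over an element or face containing that node. If a node in $\Omega$ lies in an element of $\grid\setminus\bis(\grid_*)$, we choose this set within such an element. Since $v$ is a polynomial of degree at most $p$ on these elements, and since $v=Iv=0$ on $\partial\Omega$, we have $v-Iv=0$ on all elements of $\grid\setminus\bis(\grid_*)$. Moreover, for $K\in\grid$,
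\[
 h_K^{-1}\|v-Iv\|_K+\|\nabla(v-Iv)\|_K\lesssim\|\nabla v\|_{\widetilde\omega_K},
\]
where $\widetilde\omega_K$ is the union of the elements touching $K$.

Put $w_S:=\phi_S(v-Iv)$ for $S\in\stars(\grid)$. These functions add up to $v-Iv$, and $w_S=0$ unless $S\in\G(\grid_*)$. Each $w_S$ vanishes on $\partial\omega_S$ and is piecewise of degree at most $p+1$ over $\grid\vee\grid_*$, whence $w_S\in\W(S)$. The above estimate yields $\sum_S\|\nabla w_S\|_{\omega_S}^2\lesssim\en{v}^2$ and $\en{Iv}\lesssim\en{v}$. Using the Galerkin equations over $\grid\vee\grid_*$ and over $\grid$, we conclude
\begin{align*}
 \en{v}^2=\dual{\Res(V)}{v}
 &=\sum_{S\in\stars(\grid)\cap\G(\grid_*)}\dual{\Res(V)}{w_S}+a(U_\grid-V,Iv)
\\
 &\lesssim\Big(\eta\big(V,\stars(\grid)\cap\G(\grid_*)\big)+\en{U_\grid-V}\Big)\en{v}.
 \qedhere
\end{align*}
\end{proof}

\subsection{Towards an instance optimal marking}

Suppose that a comparison mesh is noticeably better than the current approximation. Then either solving more accurately pays off, or the good stars carry a definite portion of the residual.

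\begin{lem}[Solving or refining]
\label{L:dichotomy}
Set $\kappa:=1/(4C_1C_2)$. Let $\delta\in(0,1]$, and let $\grid$, $\grid_*$, $V$ be as in Lemma~\ref{L:bounds}. If $\en{u-V}^2>(1+\delta)\en{u-U_{\grid_*}}^2$, then at least one of the following holds:
\begin{gather}
\label{eq:solve}
 \en{U_\grid-V}^2\ge\kappa\delta\,\en{u-V}^2,
\\
\label{eq:refine}
 \eta\big(V,\stars(\grid)\cap\G(\grid_*)\big)^2\ge\kappa\delta\,\eta(V,\stars(\grid))^2>0 .
\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:pyth} and $\V(\grid_*)\subset\V(\grid\vee\grid_*)$,
\[
 \en{U_{\grid\vee\grid_*}-V}^2\ge\en{u-V}^2-\en{u-U_{\grid_*}}^2\ge\frac\delta2\en{u-V}^2>0 .
\]
If \eqref{eq:solve} fails, then \eqref{eq:upper} implies
\[
 \eta\big(V,\stars(\grid)\cap\G(\grid_*)\big)^2\ge\frac{\delta}{4C_2}\en{u-V}^2>0,
\]
and \eqref{eq:lower} yields \eqref{eq:refine}.
\end{proof}

We do not know which stars are good. However, if we draw a star with probability proportional to $\eta(V,S)^2$, then \eqref{eq:refine} says that it is good with probability at least $\kappa\delta$. A refined star never returns, and there are only $C_\G|\grid_*|$ good ones. Hence \eqref{eq:refine} should not occur much more often than $|\grid_*|/\delta$ times. This reasoning does not require that any single refinement reduces the error.

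With finite information, we shall know $\eta(V,S)$ only up to random factors, which are neither bounded above nor bounded away from zero. The following notion isolates what we need from them. We say that $V\in H^1_0(\Omega)$ is \emph{discrete on $S$} if it is a polynomial of degree at most $p$ on each element of $S$.

\begin{defn}[Admissible indicators]
\label{D:adm}
Indicators $\est(V,S)\ge0$ are \emph{admissible} with horizon $\hor$ and constant $\mu\ge1$ if there are independent random variables $X_S$, $S\in\allstars$, called \emph{seeds}, with the following properties. The function $\est(\cdot,S)$ is determined by the data and $X_S$. Furthermore, there are $\lambda_S,\Lambda_S>0$, also determined by the data and $X_S$, such that almost surely
\begin{equation}
\label{eq:adm}
 \lambda_S\,\eta(V,S)^2\le\est(V,S)^2\le\Lambda_S\,\eta(V,S)^2
 \qquad\text{for all $V$ discrete on $S$},
\end{equation}
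and $\Ex\lambda_S^{-2}\le\mu^2$ as well as $\Ex\Lambda_S\le\mu$.
\end{defn}

In the rest of this section, constants may also depend on $\mu$.

\subsection{The adaptive algorithm}
\label{s:algo}

Let $\Solve$ be a deterministic routine such that, for some $\rho\in[0,1)$ and all $V\in\V(\grid)$, we have $\Solve(\grid,V)\in\V(\grid)$ and
\[
 \en{U_\grid-\Solve(\grid,V)}\le\rho\,\en{U_\grid-V}.
\]
In view of \eqref{eq:pyth}, this means
\begin{equation}
\label{eq:solver}
 \en{u-\Solve(\grid,V)}^2\le\en{u-V}^2-(1-\rho^2)\en{U_\grid-V}^2 .
\end{equation}

The algorithm starts with $\grid:=\grid_0$ and $V:=U_{\grid_0}$ and runs through the \emph{stages} $N=1,2,4,\dots$. Stage $N$ has its own horizon, a number $L=L(N)$ that divides $N$, and admissible indicators whose seeds are independent of all previous stages. The constant $\mu$ is the same for all stages. The stage consists of the following steps for $k=1,\dots,N$.
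\begin{enumerate}[label=\arabic*.]
\item \textsc{Estimate.} Determine $\est(V,S)$ for all $S\in\stars(\grid)$.
\item \textsc{Mark.} Draw one star $S_k\in\stars(\grid)$ with probability proportional to $\est(V,S)^2$. If all indicators vanish, draw uniformly.
\item \textsc{Refine.} Set $\grid:=\Refine(\grid,S_k)$.
\item \textsc{Solve.} If $k$ is a multiple of $N/L$, set $V:=\Solve(\grid,V)$.
\end{enumerate}
The draws are realized with auxiliary random numbers that are independent of each other and of the seeds. We write $\grid_N$ and $U_N$ for the values of $\grid$ and $V$ at the end of stage $N$, and $U_{1/2}:=U_{\grid_0}$. Two versions are of interest:
\begin{itemize}
\item the \emph{basic version}, where $L=N$ and $\rho=0$, so that each step starts with $V=U_\grid$;
\item the \emph{economical version}, where $L$ is the largest power of two that does not exceed $1+\log_2N$, and $\rho<1$ is arbitrary.
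\end{itemize}

By \eqref{eq:solver}, the error $\en{u-V}$ never increases. Fewer than $2N$ stars are marked up to the end of stage $N$. Thus, whatever the outcome of the random choices, \ref{B4} and Lemma~\ref{L:count} give a constant $C_\stars\ge1$ such that
\begin{equation}
\label{eq:size}
 N\le|\grid_N|\lesssim N,
 \quad\text{and at most $C_\stars N$ different stars occur in stage $N$.}
\end{equation}

\subsection{Counting productive steps}

We fix a stage $N$ and condition on all previous stages. Let $\stars_k$, $\eta_k(S)$ and $\est_k(S)$ be the stars, residual norms and indicators at the beginning of step $k$. Given a non-random set $\G\subset\allstars$ and $\gamma\in(0,1]$, we call step $k$ \emph{productive} if
\begin{equation}
\label{eq:productive}
 \sum_{S\in\stars_k\cap\G}\eta_k(S)^2\ge\gamma\sum_{S\in\stars_k}\eta_k(S)^2>0 .
\end{equation}
A productive step need not hit $\G$ with a decent probability, because the indicators may be too small on $\G$ or too large elsewhere. Both defects persist as long as the affected stars do. We compensate for the first one by weighting hits with $1/\lambda_S$, and for the second one by observing that overestimated stars are rare and tend to be drawn, and thereby removed.

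\begin{lem}[Few productive steps]
\label{L:productive}
There are constants $c_3,C_3>0$ such that, if $\#\G\le c_3\gamma N$, then
\[
 \Prob\big(\text{at least $N/2$ steps of stage $N$ are productive}\big)\le\frac{C_3}{\gamma N}.
\]
\end{lem}

\begin{proof}
Set $t:=16C_\stars\mu$ and $c_3:=1/(16t\mu)$. We assign to each star the reward
\[
 g(S):=\frac{t}{\gamma\lambda_S}\,\one_{\{S\in\G\}}+\one_{\{\Lambda_S>t\}} .
\]
Let $\pi_k(S)$ be the probability with which $S\in\stars_k$ is drawn in step $k$, and let $\bar g_k:=\sum_{S\in\stars_k}\pi_k(S)g(S)$.

We first show that $\bar g_k\ge1$ in every productive step. In such a step, we have $\est_k^2:=\sum_{S\in\stars_k}\est_k(S)^2>0$ and $\pi_k(S)=\est_k(S)^2/\est_k^2$. Using the left inequality in \eqref{eq:adm}, then \eqref{eq:productive}, and then the right inequality in \eqref{eq:adm}, we get
\[
 \sum_{S\in\stars_k\cap\G}\frac{t\,\pi_k(S)}{\gamma\lambda_S}
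 \ge\frac{t}{\gamma\est_k^2}\sum_{S\in\stars_k\cap\G}\eta_k(S)^2
 \ge\frac{t}{\est_k^2}\sum_{S\in\stars_k}\eta_k(S)^2
 \ge\sum_{S\in\stars_k,\ \Lambda_S\le t}\pi_k(S).
\]
The second part of the reward contributes the probabilities of the remaining stars, and so $\bar g_k\ge1$.

No star is drawn twice. Consequently, the number of productive steps is at most
\begin{equation}
\label{eq:three}
 \sum_{k=1}^N\bar g_k\le Y_1+Y_2+Z,
\end{equation}
where
\begin{gather*}
 Y_1:=\frac t\gamma\sum_{S\in\G}\frac1{\lambda_S},
 \qquad
 Z:=\sum_{k=1}^N\big(\bar g_k-g(S_k)\big),
\\
 Y_2:=\#\{S\in\stars_1\cup\dots\cup\stars_N\mid\Lambda_S>t\}.
\end{gather*}
We estimate the three terms with Chebyshev's inequality.

The term $Y_1$ is a sum of independent variables over a non-random set. Its mean is at most $t\mu\,\#\G/\gamma\le N/16$, and its variance is at most
\begin{equation}
\label{eq:second}
 \frac{t^2}{\gamma^2}\sum_{S\in\G}\Ex\lambda_S^{-2}\le\frac{t^2\mu^2\,\#\G}{\gamma^2}\lesssim\frac N\gamma .
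\end{equation}
Hence $\Prob(Y_1>N/8)\lesssim1/(\gamma N)$.

For $Y_2$, we list the stars $S^1,S^2,\dots$ of $\stars_1\cup\dots\cup\stars_N$ in the order of their first occurrence, breaking ties by a fixed enumeration of $\allstars$. By \eqref{eq:size}, the list has at most $C_\stars N$ entries. Let $\chi_i:=1$ if $S^i$ exists and $\Lambda_{S^i}>t$, and $\chi_i:=0$ otherwise. Let $\mathcal H_i$ be the $\sigma$-algebra generated by all auxiliary random numbers and by $S^1,\dots,S^i$ together with their seeds. A star is created by steps that use only the seeds of stars preceding it in the list. Thus $\mathcal H_{i-1}$ determines whether $S^i$ exists and which star it is, and conditioning on $\mathcal H_{i-1}$ does not change the law of the seed of this star. Markov's inequality gives $\Ex(\chi_i\mid\mathcal H_{i-1})\le\mu/t$, so that
\[
 Y_2\le\frac N{16}+\sum_{i\le C_\stars N}\big(\chi_i-\Ex(\chi_i\mid\mathcal H_{i-1})\big).
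\]
The terms of the sum are martingale differences of modulus at most one. Its second moment is therefore at most $C_\stars N$, and $\Prob(Y_2>N/8)\lesssim1/N$.

For $Z$, we use another filtration. Given \emph{all} seeds and $S_1,\dots,S_{k-1}$, the conditional mean of $g(S_k)$ is $\bar g_k$. Hence $Z$ is a sum of martingale differences, too. Using once more that no star is drawn twice, and then \eqref{eq:second}, we obtain
\[
 \Ex Z^2\le\Ex\sum_{k=1}^Ng(S_k)^2
 \le\frac{2t^2}{\gamma^2}\sum_{S\in\G}\Ex\lambda_S^{-2}+2N\lesssim\frac N\gamma .
\]
This gives $\Prob(Z\ge N/4)\lesssim1/(\gamma N)$. Outside the three exceptional events, the right-hand side of \eqref{eq:three} is less than $N/2$.
\end{proof}

\subsection{Bounds for the plain error}

We combine the preceding two lemmas.

\begin{thm}[Abstract bound for one stage]
\label{T:stage}
There are constants $c\in(0,1]$ and $C>0$ with the following property. Let $f\in H^{-1}(\Omega)$ and $\delta\in(0,1]$, let $\hor$ be the horizon of stage $N$, and let $\grid_*\in\grids$ satisfy $\grid_*\le\hor$ and $|\grid_*|\le c\delta N$. Then, conditionally on the previous stages and with probability at least $1-C/(\delta N)$,
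\begin{equation}
\label{eq:stage}
 \en{u-U_N}^2\le\max\Big\{(1+\delta)\en{u-U_{\grid_*}}^2,\
 e^{-c(1-\rho^2)\delta L}\en{u-U_{N/2}}^2\Big\}.
\end{equation}
For the basic version, the second entry of the maximum can be omitted.
\end{thm}

\begin{proof}
Take $\G:=\G(\grid_*)$, $\gamma:=\kappa\delta$, $c:=\min\{\kappa/2,\,c_3\kappa/C_\G\}$ and $C:=C_3/\kappa$. By Lemmas~\ref{L:count} and~\ref{L:productive}, with probability at least $1-C/(\delta N)$ more than $N/2$ steps are not productive. Assume that this event occurs and that $\en{u-U_N}^2>(1+\delta)\en{u-U_{\grid_*}}^2$. As the error never increases, Lemma~\ref{L:dichotomy} applies at the beginning of every step. Hence \eqref{eq:solve} holds in every step that is not productive. In the basic version this is impossible, since $V=U_\grid\neq u$.

In general, split the stage into $L$ blocks of $N/L$ steps. Within a block, $V$ is fixed until the final call of $\Solve$. More than $L/2$ blocks contain a step with \eqref{eq:solve}. By \eqref{eq:pyth}, the quantity $\en{U_\grid-V}$ does not decrease when $\grid$ is refined, so \eqref{eq:solve} still holds when $\Solve$ is called. By \eqref{eq:solver}, each of these blocks reduces the squared error at least by the factor $1-(1-\rho^2)\kappa\delta$. This proves \eqref{eq:stage}.
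\end{proof}

\begin{cor}[Abstract instance optimality]
\label{C:opt}
Suppose that, for each $N$, the horizon $\hor$ of stage $N$ satisfies $\grid_*\le\hor$ whenever $|\grid_*|\le N$. Let $f\in H^{-1}(\Omega)$, $\delta\in(0,1]$ and $n\in\N_0$, and consider the inequality
\begin{equation}
\label{eq:opt}
 \en{u-U_N}^2\le(1+\delta)\,\sigma_n(u)^2 .
\end{equation}
The basic version has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $n\le c\delta N$, then \eqref{eq:opt} holds with probability at least $1-C/(\delta N)$.
\item Almost surely, \eqref{eq:opt} holds with $n=\lfloor c\delta N\rfloor$ for all but finitely many $N$.
\item The first $N$ for which \eqref{eq:opt} holds satisfies $\Ex N\lesssim(n+1)/\delta$.
\end{enumerate}
Both versions have the following property.
\begin{enumerate}[label=(\roman*),start=4]
\item If $|u|_s<\infty$, then $\limsup_{N\to\infty}N^s\en{u-U_N}\le\sqrt2\,c^{-s}|u|_s$ almost surely.
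\end{enumerate}
\end{cor}

\begin{proof}
Item (i) is Theorem~\ref{T:stage} for a minimizer $\grid_*$ in \eqref{eq:sigma}. Since $N$ runs through the powers of two, the failure probabilities are summable, and the Borel--Cantelli lemma gives (ii).

For (iii), let $N_1\lesssim(n+1)/\delta$ be the smallest power of two with $c\delta N_1\ge n$ and $\delta N_1\ge4C$. Conditionally on its past, each stage from $N_1$ on fails to achieve \eqref{eq:opt} with probability at most $1/4$. The expectation in question is thus at most $\sum_{i\ge0}4^{-i}2^iN_1=2N_1$.

For (iv), take $\delta=1$ and $n=\lfloor cN\rfloor$, and put $e_N:=N^s\en{u-U_N}$. We have $\sigma_n(u)\le(cN)^{-s}|u|_s$ and $L(N)\to\infty$. By \eqref{eq:stage} and the Borel--Cantelli lemma, almost surely $e_N\le\max\{\sqrt2\,c^{-s}|u|_s,\ e_{N/2}/2\}$ for all large $N$. The claim follows.
\end{proof}

\section{Realizations with exact and with finite information}
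\label{s:real}

It remains to provide admissible indicators. We give two realizations. The first one assumes that the error-dominated oscillation is known. The second one uses only evaluations of the data.

\subsection{The estimator with error-dominated oscillation}
\label{s:KV}

Let $A$ be the identity and $p=1$. Kreuzer and Veeser~\cite[\S\S3.4--3.6]{KV} associate with each element and each interelement face $i$ of $\grid$ a test function $\psi_i$, which is piecewise of degree at most $d+1$, and define
\[
 \Pro r:=\sum_i\dual{r}{\psi_i}\chi_i,\qquad r\in H^{-1}(\Omega),
\]
where $\chi_i$ denotes integration over $i$. Let $S$ be the star of a vertex $z$, and let $\mathcal I_S$ collect the elements and interelement faces containing $z$. The restriction of $\Pro r$ to $H^1_0(\omega_S)$ depends on the mesh only through $S$. They prove that $\Pro\Delta V=\Delta V$ for $V\in\V(\grid)$, and that
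\begin{equation}
\label{eq:KVprop}
 \sum_{i\in\mathcal I_S}\frac{\dual{r}{\psi_i}^2}{\|\nabla\psi_i\|_\Omega^2}
 \simeq\|\Pro r\|_{H^{-1}(\omega_S)}^2\lesssim\|r\|_{H^{-1}(\omega_S)}^2 .
\end{equation}
Their estimator consists of the indicators
\begin{equation}
\label{eq:KV}
 \est(V,S)^2:=\sum_{i\in\mathcal I_S}\frac{\dual{f+\Delta V}{\psi_i}^2}{\|\nabla\psi_i\|_\Omega^2}
 +\|f-\Pro f\|_{H^{-1}(\omega_S)}^2 .
\end{equation}

\begin{thm}[Instance optimality with error-dominated oscillation]
\label{T:KV}
For the Poisson problem with linear elements and any $f\in H^{-1}(\Omega)$, the algorithm of \S\ref{s:algo} with the indicators \eqref{eq:KV} has all the properties stated in Corollary~\ref{C:opt}.
\end{thm}

\begin{proof}
For $r:=f+\Delta V=\Res(V)$, we have $r-\Pro r=f-\Pro f$. Hence \eqref{eq:KVprop} and the triangle inequality give $\est(V,S)\simeq\|r\|_{H^{-1}(\omega_S)}$. The indicators are thus admissible with horizon $\infty$ and constant $\lambda_S$, $\Lambda_S$.
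\end{proof}

\subsection{An estimator based on random test functions}
\label{s:gauss}

We return to general $A$ and $p$ and take a horizon $\hor\in\grids$, so that the spaces $\W(S)$ are finite-dimensional. Let $\V(S)$ be the space of continuous functions on $\omega_S$ that are polynomials of degree at most $p$ on the elements of $S$, and set
\[
 m_S:=\dim\V(S)+5\lesssim1 .
\]
A \emph{probe} for $S$ is a function $\xi=\sum_j\zeta_jw_j$, where $(w_j)_j$ is a basis of $\W(S)$ that is orthonormal in $H^1_0(\omega_S)$, and the $\zeta_j$ are independent standard normal variables. When a star $S$ first occurs in a stage, we draw independent probes $\xi_{S,1},\dots,\xi_{S,m_S}$. They form its seed, and we define
\begin{equation}
\label{eq:gauss}
 \est(V,S)^2:=\frac1{m_S}\sum_{i=1}^{m_S}\big(\dual{f}{\xi_{S,i}}-a(V,\xi_{S,i})\big)^2 .
\end{equation}
For fixed $V$, this is an unbiased estimate of $\eta(V,S)^2$. In the algorithm, however, $V$ depends on the probes. What saves us is that all residuals that may occur on $S$ lie in one space of bounded dimension, however rough $f$ and $A$ are.

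\begin{lem}[Admissibility of probes]
\label{L:gauss}
The indicators \eqref{eq:gauss} are admissible with horizon $\hor$ and with a constant $\mu$ that depends only on $d$, $p$ and $n_0$.
\end{lem}

\begin{proof}
Equip $\W(S)$ with the scalar product of $H^1_0(\omega_S)$. Let $E\subset\W(S)$ be spanned by the Riesz representatives of $f$ and of the functionals $a(w,\cdot)$, $w\in\V(S)$. This space is not random, and $D:=\dim E\le m-4$, where $m:=m_S$. If $D=0$, both sides of \eqref{eq:adm} vanish and we take $\lambda_S=\Lambda_S=1$. So let $D\ge1$ and fix an orthonormal basis of $E$.

If $V$ is discrete on $S$, the Riesz representative of $\Res(V)$ lies in $E$. Denoting its coordinate vector by $x\in\R^D$, we have
\[
 \eta(V,S)=|x|\qquad\text{and}\qquad\est(V,S)^2=m^{-1}|Gx|^2,
\]
where $G\in\R^{m\times D}$ contains the scalar products of the probes with the basis of $E$. The matrix $G$ does not depend on $V$, and its entries are independent and standard normal. In particular, it has rank $D$ almost surely. Therefore \eqref{eq:adm} holds with
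\[
 \Lambda_S:=m^{-1}\operatorname{tr}(G^\top G)
 \qquad\text{and}\qquad
 \lambda_S^{-1}:=m\operatorname{tr}\big((G^\top G)^{-1}\big).
\]
Clearly, $\Ex\Lambda_S=D$. The $j$-th diagonal entry of $(G^\top G)^{-1}$ is $1/q_j$, where $q_j$ is the squared distance of the $j$-th column of $G$ from the span of the other columns. It has a $\chi^2$-distribution with $\nu=m-D+1\ge5$ degrees of freedom, whence $\Ex q_j^{-2}=1/((\nu-2)(\nu-4))\le1$. By the Cauchy--Schwarz inequality, $\Ex\lambda_S^{-2}\le m^2D^2$. We may thus take $\mu:=\max_Sm_S^2$.
\end{proof}

We arrive at our main result.

\begin{thm}[Instance optimality with finite information]
\label{T:main}
Run the basic version of the algorithm of \S\ref{s:algo} with the indicators \eqref{eq:gauss}, where the horizon of stage $N$ is the uniform mesh of generation $N$. There are constants $c,C>0$, depending only on $\grid_0$, $d$, $p$, $\alpha_0$ and $\alpha_1$, such that the following holds for every $f\in H^{-1}(\Omega)$ and $N=1,2,4,\dots$.
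\begin{enumerate}[label=(\roman*)]
\item We always have $|\grid_N|\le CN$, and $U_N=U_{\grid_N}$ is computed from at most $CN$ evaluations \eqref{eq:info} in total.
\item For all $\delta\in(0,1]$ and $n\le c\delta N$,
\[
 \Prob\Big(\en{u-U_N}^2\le(1+\delta)\,\sigma_n(u)^2\Big)\ge1-\frac{C}{\delta N}.
\]
\end{enumerate}
Moreover, statements (ii)--(iv) of Corollary~\ref{C:opt} hold.
\end{thm}

\begin{proof}
If $|\grid_*|\le N$, then all elements of $\grid_*$ have generation at most $N$, so the horizon of stage $N$ refines $\grid_*$. Lemma~\ref{L:gauss} and Corollary~\ref{C:opt} therefore give all error bounds, and \eqref{eq:size} bounds $|\grid_N|$.

It remains to count the evaluations. When a star $S$ first occurs in a stage, we evaluate $\dual{f}{v}$ and $a(w,v)$, where $w$ runs through a basis of $\V(S)$, and $v$ runs through the probes of $S$ and the Lagrange basis functions of $\V(\grid)$ supported in $\omega_S$. These are $O(1)$ numbers. They determine $\est(V,S)$ for every $V$ that is discrete on $S$. Since each Lagrange basis function is supported in some star, they also determine the Galerkin system of every mesh of the stage. By \eqref{eq:size}, stage $N$ thus needs $O(N)$ evaluations, and so do all stages up to $N$ together.
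\end{proof}

\begin{rem}[Optimality without certificate]
The method does not deliver an upper bound for the error, because its indicators do not see beyond the horizon. There is thus no conflict with \cite[Lemma~2]{KV}. The part of the residual that remains unseen cannot be exploited by any competing mesh either. In this sense, the oscillation is needed for certifying an approximation, but not for constructing a near-best one.
\end{rem}

\begin{rem}[Smaller horizons]
Theorem~\ref{T:stage} and Lemma~\ref{L:gauss} hold for every horizon $\hor\in\grids$. If one is content to compete with the coarsenings of a given fine mesh, for instance the mesh on which the data are stored, then this mesh can serve as the horizon in all stages.
\end{rem}

\subsection{Computational cost}

The basic version solves one linear system per step. The economical version avoids this and still attains every algebraic rate. In the following statement, an evaluation \eqref{eq:info}, including the generation of its test function, counts as one operation. We also assume that a call of $\Solve$ takes $O(\#\grid)$ operations. An example is one step of steepest descent with an optimal multilevel preconditioner for the Laplacian; see Chen, Nochetto, and Xu~\cite{CNX}.

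\begin{cor}[Optimal rates at almost linear cost]
With the indicators and horizons of Theorem~\ref{T:main}, the economical version computes $U_N$ with $O(N)$ evaluations and $O(N\log(2N))$ operations. If $|u|_s<\infty$ for some $s>0$, then almost surely
\[
 \limsup_{N\to\infty}N^s\en{u-U_N}\le\sqrt2\,c^{-s}|u|_s .
\]
\end{cor}

\begin{proof}
The rate is Corollary~\ref{C:opt}\,(iv), and the evaluations are counted as before. Between two calls of $\Solve$, the function $V$ is fixed, so only the indicators of new stars have to be computed, each in $O(1)$ operations. We store the squared indicators in a balanced binary tree of partial sums. Then an insertion, a deletion or a draw takes $O(\log(2N))$ operations, and by \eqref{eq:size} stage $N$ has $O(N)$ of them. Refinement takes $O(1)$ operations per bisection. Each of the $L\le1+\log_2N$ calls of $\Solve$, together with the assembly before it and the update of all indicators after it, takes $O(N)$ operations. Summing over the stages finishes the proof.
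\end{proof}

\section{Limits of classical techniques}
\label{s:limits}

We finally show that the two random ingredients cannot be replaced by their classical counterparts. All examples are built from finite element functions that coarse meshes do not notice.

\subsection{Hidden functions}

\begin{lem}[Hidden functions]
\label{L:hidden}
Let $q\in\N$. There is a constant $C_0\ge1$, depending only on $\grid_0$, $d$ and $q$, such that for every simplex $K$ of the forest there are $\grid_K\in\grids$ and $e_K\in\V(\grid_K)\cap H^1_0(K)$ with
\[
 |\grid_K|\le C_0(\gen K+1),\qquad\en{e_K}=1,
\]
and $a(e_K,w)=0$ for every $w\in H^1(\Omega)$ that is a polynomial of degree at most $q$ on $K$.
\end{lem}

\begin{proof}
By \ref{B1}, the descendants of $K$ of generation $\gen K+r_0$ have diameters $\lesssim2^{-r_0/d}h_K$, while $K$ contains a ball of radius $\simeq h_K$. We can thus fix $r_0$ independently of $K$ such that the number of their vertices in the interior of $K$ exceeds the dimension of the space $\Pol_q$ of polynomials of degree at most $q$. Starting from $\grid_0$, we create these descendants by marking at most $\gen K+2^{r_0}$ simplices, one at a time. By \ref{B4}, the resulting mesh $\grid_K$ has the claimed size. The hat functions of the said vertices are supported in $K$, and some nontrivial combination of them is $a$-orthogonal to $\Pol_q$. We normalize it.
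\end{proof}

In what follows, $\ell\in\N_0$, $R:=2^\ell$, and $K_1,\dots,K_R$ are the descendants of generation $\ell$ of a fixed element of $\grid_0$. We prescribe solutions $u$ and take the corresponding loads $f=a(u,\cdot)$. Notice that hidden functions of non-overlapping simplices are $a$-orthonormal. By \ref{B2}, a linear combination of them is discrete over a mesh whose size is at most the sum of the sizes $|\grid_K|$.

\subsection{Classical versus random marking}

Consider the setting of \S\ref{s:KV} and the standard loop, which starts from $\grid_0$. In each iteration, it computes $U_\grid$ and the indicators \eqref{eq:KV}, marks a set of stars, and calls $\Refine$ with all their elements. \emph{Maximum marking} with $\theta\in(0,1]$ selects the stars whose squared indicator is at least $\theta$ times the largest one. \emph{D\"orfler marking} with $\theta\in(0,1)$ selects stars in the order of decreasing indicators until their squared indicators sum up to at least $\theta$ times the total.

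\begin{thm}[Suboptimality of classical marking]
\label{T:fail}
For each of the two strategies and each parameter $\theta$, there is a sequence of loads in $H^{-1}(\Omega)$, and for each load an iterate $\grid$ of the standard loop, such that
\[
 \frac{|\grid|^s\,\en{u-U_\grid}}{|u|_s}\to\infty
 \qquad\text{for every }s>0 .
\]
In particular, the standard loop is neither rate optimal nor instance optimal.
\end{thm}

\begin{proof}
In this proof, constants may depend on $\theta$, and $\ell$ is even and large. Let $x_i$ be the center of the inscribed ball of $K_i$, so that $|x_i-x_j|\gtrsim2^{-\ell/d}$ for $i\neq j$. We shall declare each index $i$ to be either \emph{shallow} or \emph{deep}. Let $T_i\ni x_i$ be a descendant of $K_i$, of generation $\ell+r$ if $i$ is shallow and of generation $J\ge\ell+r$ if $i$ is deep. With Lemma~\ref{L:hidden} for $q=d+1$, set
\[
 u:=\sum_{i=1}^R\sqrt{\beta_i}\,e_{T_i},
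\]
where $\beta_i=1$ for shallow $i$ and $\beta_i\ge n_0+1$ for deep $i$.

As long as no $T_i$ has been bisected, $f$ annihilates all continuous piecewise polynomials of degree at most $d+1$ over $\grid$. Then $U_\grid=0$ and $\Pro f=0$, so the error equals $\en{u}$ and
\begin{equation}
\label{eq:weights}
 \est(U_\grid,S)^2=\|f\|_{H^{-1}(\omega_S)}^2=\sum_{T_i\subset\omega_S}\beta_i=:\beta(S).
\end{equation}
Call a star \emph{coarse} if it contains an element of generation less than $\ell$. Any other star contains at most $n_0$ of the simplices $T_i$.

We claim that, for a sufficiently large constant $r$, the following holds. If the strategy marks only stars with $\beta(S)>n_0$ whenever \eqref{eq:weights} is valid, then no $T_i$ is bisected in the first $J$ iterations. Indeed, by \ref{B3}, the largest generation grows by at most one per iteration, which settles the deep indices. Consider the first iteration that bisects a shallow $T_i$. It creates an element in $T_i$ of generation greater than $\ell+r$. By \ref{B3}, some marked star $S$ contains an element of generation at least $\ell+r$ at distance $\lesssim2^{-(\ell+r)/d}$ from $T_i$. For $r\ge g_0$, this star is not coarse. Since $\beta(S)>n_0$, it contains a deep $T_j$. The diameters of $T_i$ and $\omega_S$ are $\lesssim2^{-(\ell+r)/d}$, and so $|x_i-x_j|\lesssim2^{-(\ell+r)/d}$. This is impossible if $r$ is large enough, and the claim is proved.

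For \emph{maximum marking}, we take $J:=R^{3/2}$ and a single deep index, with weight $(n_0+1)/\theta$. Every marked star has $\beta(S)\ge n_0+1$, so the claim applies. After $J$ iterations, we have $|\grid|\ge R^{3/2}$.

For \emph{D\"orfler marking}, we take $J:=2R\,\#\grid_0$ and $R^{1/2}+1$ deep indices. Of these, $R^{1/2}$ have the weight $B:=n_0+1$. The remaining one has the weight $B_0$ defined by
\[
 B_0+R^{1/2}B=\frac{\theta}{1-\theta}\big(R-R^{1/2}-1\big).
\]
For large $\ell$, we have $B\le B_0\lesssim R$, and the left-hand side equals $\theta\sum_i\beta_i$. Each $T_i$ lies in exactly $d+1$ stars. The marking criterion thus asks for stars of total weight at least $(d+1)(B_0+R^{1/2}B)$. The stars containing a deep $T_i$ already provide this amount, and each of them has $\beta(S)\ge B$. Hence only stars with $\beta(S)\ge B$ are marked, and the claim applies again.

We count the bisections. An iteration that marks a coarse star bisects a simplex of generation less than $\ell$, so there are fewer than $R\,\#\grid_0=J/2$ such iterations. In each of the other iterations, $k$ marked stars have total weight at most $(d+1)B_0+kn_0B$. This forces $k\ge(d+1)R^{1/2}/n_0$, so at least $R^{1/2}/n_0$ elements are bisected. After $J$ iterations, we therefore have $|\grid|\gtrsim R^{3/2}$.

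In both cases, we have found an iterate with
\[
 |\grid|\gtrsim R^{3/2}\qquad\text{and}\qquad\en{u-U_\grid}=\en{u}\simeq R^{1/2}.
\]
On the other hand, $O(R\ell)$ bisections resolve all shallow terms of $u$ and, for D\"orfler marking, also the term with weight $B_0$. The remaining terms have norm $\lesssim R^{1/4}$, and $O(R^{3/2})$ bisections resolve all of $u$. Consequently,
\[
 |u|_s\lesssim(R\ell)^sR^{1/2}+R^{3s/2}R^{1/4},
\]
with a constant that also depends on $s$. The quotient in the statement is thus $\gtrsim\min\{(R^{1/2}/\ell)^s,\,R^{1/4}\}$, which tends to infinity with $\ell$.
\end{proof}

In this example, the indicators are exactly the local errors on the stars. The failure is therefore due to the marking alone, and Theorem~\ref{T:KV} shows that random marking removes it. There is no conflict with \cite{DS,Li}, which concern square integrable loads and the error augmented by a data term.

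\subsection{Deterministic versus random evaluations}

We return to general $A$ and $p$. An \emph{algorithm with $m$ evaluations} may know $A$ completely. It asks for at most $m$ numbers $\dual{f}{v_j}$, where each $v_j\in H^1_0(\Omega)$ may depend on the previous answers, and it returns an arbitrary function $\widetilde u\in H^1_0(\Omega)$.

\begin{thm}[Deterministic evaluations]
\label{T:det}
Consider a deterministic algorithm with $m\ge1$ evaluations, and let $C_0$ be the constant of Lemma~\ref{L:hidden} for $q=1$.
\begin{enumerate}[label=(\roman*)]
\item If $n\ge C_0$ and $\en{u-\widetilde u}\le\Theta\,\sigma_n(u)$ for all $f\in H^{-1}(\Omega)$, then
\[
 m\ge\frac{2^{n/C_0}}{4(1+\Theta^2)} .
\]
\item If $0<s<1/2$, then, with a constant that also depends on $s$,
\[
 \sup_{|u|_s\le1}\en{u-\widetilde u}\gtrsim\big(\log(m+1)\big)^{-s}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $v_1,v_2,\dots$ be the test functions that the algorithm uses for $f=0$. Let $F$ be the span of the orthonormal functions $e_i:=e_{K_i}$, $i=1,\dots,R$. Project the $v_j$ onto $F$, and let $Q$ be the projection onto the span of the resulting functions; all projections are $a$-orthogonal. Then $\sum_i\en{Qe_i}^2=\operatorname{rank}Q\le m$, so there is an index $i$ with $\en{Qe_i}^2\le m/R$. Set $u:=e_i-Qe_i$.

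We have $a(u,v_j)=0$ for all $j$. The algorithm therefore returns the same function for all multiples of $u$. For one of the solutions $\pm u$, its error is at least $\en{u}$. Moreover, $1-m/R\le\en{u}^2\le1$, and Lemma~\ref{L:hidden} gives
\begin{equation}
\label{eq:spike}
 \sigma_n(u)^2\le\frac mR\quad\text{for }n\ge C_0(\ell+1),
 \qquad
 \sigma_n(u)=0\quad\text{for }n\ge C_0R(\ell+1).
\end{equation}

For (i), take $\ell:=\lfloor n/C_0\rfloor-1$. Then $1-m/R\le\Theta^2m/R$ and $R\ge2^{n/C_0}/4$, which gives the claim.

For (ii), take the smallest $\ell$ with $R^{1-2s}\ge2m$. Then $\en{u}^2\ge1/2$ and $\ell+1\lesssim\log(m+1)$. By \eqref{eq:spike},
\[
 |u|_s\lesssim(\ell+1)^s\big(1+R^s(m/R)^{1/2}\big)\lesssim(\ell+1)^s .
\]
It remains to apply the algorithm to $\pm u/|u|_s$.
\end{proof}

For linear elements and $d\ge3$, the range $s<1/2$ in (ii) includes the rate $s=1/d$ of smooth solutions. By Theorem~\ref{T:main}, random evaluations achieve the error $O(m^{-s})$ for each $u$ with $|u|_s\le1$, with probability $1-O(1/m)$.

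We conclude with the price of this gain. The probes of Theorem~\ref{T:main} live on meshes of exponential size. The next lemma shows that no algorithm for general loads can avoid this, whether it is randomized or not.

\begin{lem}[Fine test functions are necessary]
Let $q\in\N$, and let $C_0$ be as in Lemma~\ref{L:hidden}. Consider a possibly randomized algorithm whose test functions are piecewise polynomials of degree at most $q$ over meshes in $\grids$, and suppose that the sizes $|\grid|$ of these meshes always add up to at most $2^{\ell-2}$. Then there is a load such that $\sigma_n(u)=0$ for $n\ge C_0(\ell+1)$, but $\en{u-\widetilde u}\ge\en{u}=1$ with probability at least $3/8$.
\end{lem}

\begin{proof}
Fix the random input of the algorithm and run it with $f=0$. At least $3R/4$ of the simplices $K_i$ are bisected in none of the meshes that it uses. For these indices, all evaluations vanish also for the solutions $\pm e_{K_i}$. The output is then the same for both signs, and the error is at least one for one of them. The algorithm thus fails for at least $3/8$ of the $2R$ solutions $\pm e_{K_i}$. Averaging over the random input yields the claim.
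\end{proof}

\end{document}
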